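\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\td}{trdeg}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
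\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathbf{e}}

\begin{document}
\title[Unlikely intersections in isogenous fibers]{Unlikely intersections with algebraic subgroups in the isogenous fibers of an abelian scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_0$ be an abelian variety and $\A$ an abelian scheme over a base of any dimension, both defined over $\Qb$. We prove Pink's form of the Zilber--Pink conjecture for the algebraic subgroups of those fibers of $\A$ that are isogenous to $A_0$. The codimension is optimal and there is no non-degeneracy hypothesis. The recently announced case of a single abelian variety starts an induction. As a consequence, the Mordell--Lang theorem for isogeny orbits extends to groups generated by non-constant sections. The proof works at an auxiliary prime and needs no bound for the N\'eron--Tate height of the points.
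\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Varieties are defined over $\Qb\subset\mathbb C$ unless another field is named, and subvarieties are closed. Let $\pi:\A\to S$ be an abelian scheme over a smooth irreducible variety. We write $\xi$ for a geometric generic point of $S$ and use subscripts for fibers. The \emph{variation} $\var(\A)$ is the dimension of the image of $S$ in a moduli space of polarized abelian varieties. Over a curve, it equals $1$ exactly when $\A$ is not isotrivial.

Fix an abelian variety $A_0$. For an integer $d$, let $\A_{A_0}^{[>d]}$ be the union of all algebraic subgroups of codimension greater than $d$ in all fibers of $\A$ that are isogenous to $A_0$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\V\subset\A$ be an irreducible subvariety that dominates $S$. Suppose that no irreducible component of $\V_\xi$ lies in a proper algebraic subgroup of $\A_\xi$. Then
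\[ \V\cap\A_{A_0}^{[>\dim\V-\var(\A)]} \]
is not Zariski dense in $\V$.
\end{thm}

The subgroups need not extend to subgroup schemes of $\A$. The codimension cannot be lowered. Indeed, let $\V$ lie in a fibered power of the Legendre family and let $A_0$ be a power of an elliptic curve. Then $\V_\xi$ surjects onto a product of $\dim\V-1$ of the factors, and asking these coordinates to be torsion gives a dense set of points.

Theorem \ref{thm:main} implies a statement of Mordell--Lang type in which the group moves with the fiber. Let $\mathcal B\to S$ be a second abelian scheme, with a section $P$. For $s\in S$ or $s=\xi$, put
\[ \Gamma_s=\{p\in\A_s;\ Np\in\Hom(\mathcal B_s,\A_s)\,P(s)\text{ for some }N\geq1\}. \]

\begin{thm}\label{thm:ML}
Suppose that $\var(\A\times_S\mathcal B)=\dim S$, and let $\V\subset\A$ be an irreducible subvariety that dominates $S$. Suppose that the union of the sets $\V\cap\Gamma_s$, over all $s$ for which $\A_s\times\mathcal B_s$ lies in a fixed isogeny class, is Zariski dense in $\V$. Then every irreducible component of $\V_\xi$ is a translate of an abelian subvariety by a point of $\Gamma_\xi$.
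\end{thm}

Earlier work on isogeny orbits concerns the case where $\mathcal B=A_0^r\times S$ and $P$ is constant. After results of Habegger \cite{Hab}, Pila \cite{Pila}, Gao \cite{Gao}, and others for torsion points or for curves, Dill \cite{Dill} treated subvarieties of any dimension and groups of any rank. In his theorem $S$ is a curve and $\A$ is, up to isogeny, a product of elliptic schemes subject to further conditions. Richard and Yafaev proved the Andr\'e--Pink--Zannier conjecture for the base \cite{RY25} and reduced the mixed problem to its Mordellic part \cite{RY26}. Very recently, Richard \cite{Ric} extended Dill's method to prove Pink's conjecture on Hecke orbits in the universal abelian variety over $\Qb$. This settles the case of constant $P$, which contains Theorems 1.1 and 1.3 of \cite{Dill}.

Our theorems go further by allowing non-constant $P$ and subgroups of positive dimension. For instance, let $\V$ be a family of curves of genus at least $2$ in the square of the Legendre family. A pair of integer combinations of given sections is expected to meet $\V$, so the intersection becomes unlikely only through the isogeny condition. Theorem \ref{thm:ML} applies to all such combinations at once.

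Without an isogeny condition, Pink \cite{Pink05} conjectures non-density in codimension greater than $\dim\V$. Barroero, Capuano, Ge, and Tropeano \cite{BCGT} prove this for flat subgroup schemes and non-degenerate $\V$. They also formulate a relative Mordell--Lang conjecture. When $S$ is a point, Theorem \ref{thm:main} is the abelian Zilber--Pink conjecture, proved in the recent preprint \cite{OAI}. We use that result once, to start an induction. It is not needed for Theorem \ref{thm:main} if $\A_\xi$ has trivial trace. Unlike \cite{Ric}, we do not treat varying CM factors. Our results are ineffective and are restricted to $\Qb$.

The height bounds in \cite{Dill,Ric} come from comparing points in different fibers inside one group of finite rank. No such group is available here, and we bound degrees instead. For a point $p$ of large degree $d$, we choose a prime $v$ of size about $d^\delta$. The relations satisfied by $p$ become linear conditions on its $v$-adic logarithm, and their coefficients enter only as parameters. We show that the conjugates of $p$ have bounded ramification at $v$, and then that they occupy at most $v^c$ residue classes, with $c$ independent of $\delta$. For small $\delta$, this contradicts the size of the Galois image of $A_0$.

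The division into a ramification bound and a count of residue classes follows the work of Raynaud, Coleman, and Buium \cite{Ray,Col,Bui} on the Manin--Mumford conjecture. Dogra \cite{Dog}, Dogra--Pandit \cite{DP}, and Dogra--Saha \cite{DS} have applied this circle of ideas to the Zilber--Pink conjecture in a fixed group, for curves and for unramified points. Our use of Frobenius as a difference operator is in the spirit of Hrushovski \cite{Hru}.

Section \ref{sec:prelim} collects tools, and Section \ref{sec:red} describes a minimal counterexample. Section \ref{sec:ft} contains the functional transcendence that we need. The two local bounds are proved in Sections \ref{sec:ram} and \ref{sec:count}, and the Galois estimate in Section \ref{sec:gal}. Section \ref{sec:proof} concludes. Two technical lemmas are proved in the appendices.

\section{Preliminaries and notation}\label{sec:prelim}
The letter $c$ denotes positive constants that depend only on the fixed data and may change from line to line. For a point $p$ with values in a field $\Omega$ and a derivation $D$ of $\Omega$, we write $Dp$ for the resulting tangent vector. We say that $D$ \emph{kills} $p$ if $Dp=0$. The invariant trivialization of the tangent bundle of an abelian variety is denoted by $\omega$.

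\begin{thm}[{\cite[Theorem 1.2]{OAI}}]\label{thm:OAI}
Theorem \ref{thm:main} holds when $S$ is a point.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{RY25}}]\label{thm:RY}
An irreducible subvariety of a Siegel modular variety that meets an isogeny class in a Zariski dense set is weakly special.
\end{thm}

\begin{thm}[Ax \cite{Ax}; see also \cite{Kir}]\label{thm:Ax}
Let $(\Omega,\partial)$ be an algebraically closed differential field of characteristic $0$ with constants $C$, and let $A$ be an abelian variety over $C$. Let $p\in A(\Omega)$ and $z\in\Lie A(\Omega)$ satisfy $\omega(\partial p)=\partial z\neq0$. If $H$ is the smallest abelian subvariety with $p\in H+A(C)$, then $\td_CC(p,z)\geq\dim H+1$.
\end{thm}

\subsection{Frames}
Let $\HH$ be the relative de Rham homology of $\A/S$, with its connection $\nabla$ and its Hodge subbundle $\Fil$. The de Rham realization of the tautological $1$-motive $[\Z\to\A]$ is a bundle $\MM$ with integrable connection on the total space $\A$. It is an extension of the trivial bundle by $\pi^*\HH$. For $p\in\A(\Omega)$ and $s=\pi(p)$, we have $\MM_p/\Fil=\HH_s/\Fil=\Lie\A_s$.

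A \emph{splitting} at $p$ is a lift $\varepsilon\in\MM_p$ of $1$. It has a \emph{class} $z\in\Lie\A_s$. We choose signs so that parallel transport of the canonical splitting at $0$ gives $z=\log p$. For any $z\in\Lie\A_s$ and any $D$ that kills $s$, put
\[ \eta(D)=Dz-\omega(Dp). \]
If $z$ is the class of $\varepsilon$, then $\eta(D)$ is the class of $\nabla_D\varepsilon$.

Let $H_0$ be a filtered vector space over a field that is killed by all derivations considered. A \emph{frame} at $p$ consists of a filtered isomorphism $\iota:H_0\otimes\Omega\to\HH_s$ and a splitting $\varepsilon$. We view it as an isomorphism $\e:(H_0\otimes\Omega)\oplus\Omega\to\MM_p$ and put
\[ \theta(D)=\e^{-1}\nabla_D\e,\qquad \mu(D)=(\nabla_D\iota)\iota^{-1}\in\End\HH_s. \]
The map $\Fil\to\HH_s/\Fil$ induced by $\mu(D)$ is the Kodaira--Spencer image of $Ds$.

\subsection{Frobenius}\label{sec:frob}
Suppose that $\A/S$ is defined over a number field $K$. Fix integral models, a large prime $v$, and an embedding $K\subset\Q_v$. Let $W=W(\bar{\mathbb F}_v)$ and $W_m=W[v^{1/m}]$ for $m<v-1$. Extend the Frobenius automorphism $\sigma$ of $W$ so that it fixes $v^{1/m}$. We use the following facts about the crystalline realization of a $1$-motive \cite{ABV,AB}.

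Let $x,x'\in\A(W_m)$ be such that the reduction of $x'$ is the Frobenius image of the reduction of $x$. There is an isomorphism $\Phi(x,x'):\MM_{x'}[1/v]\to\MM_x[1/v]$, analytic and horizontal in $(x,x')$ and compatible with $\sigma$. We normalize it to be the identity on the trivial quotient. Then $v\Phi$ and $\Phi^{-1}$ are integral. The semilinear operator $\varphi=\Phi(x,\sigma x)\circ\sigma$ on $\MM_x[1/v]$ commutes with homomorphisms of abelian schemes and with parallel transport inside a residue class.

At an algebraic point $x$, there is a $\varphi$-invariant splitting whose class is the $v$-adic logarithm $\log x$ \cite[Example 3.10.1]{BK}. It need not be integral. However, $1-\varphi^{-1}$ is surjective on the $W_m$-module $\HH_{\pi(x)}$, so there is also an integral invariant splitting.

The next lemma is proved in Appendix \ref{app:frob}.

\begin{lem}\label{lem:frob}
Every point of $\A$ above the generic point of $S$ has an affine \'etale neighborhood $X$ over $K$ on which $\MM$ is free and which has the following property. For all $m$ and $j$ there is $c$ such that, for large $v$, the function $\Phi$ on pairs of points of $X(W_m)$ agrees modulo $v^j$, together with its first derivatives, with a matrix of polynomials over $v^{-1}\Z_v$ of degree at most $v^c$.
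\end{lem}

\subsection{Ultraproducts}\label{sec:ultra}
We will argue by contradiction along sequences of primes $v\to\infty$. We fix a non-principal ultrafilter, write $\prod$ for ultraproducts, and suppress the index. Objects that are ultraproducts are called \emph{internal}. The letters $i$ and $j$ denote ordinary integers.

Let $F$ be an algebraically closed field that is an ultraproduct of complete extensions of $\Q_v$, or an increasing union of such ultraproducts. It has the following valuation rings and maximal ideals:
\begin{align*}
\cO&=\{|x|\leq v^{i}\text{ for some }i\geq1\},& \m&=\{|x|\leq v^{-i}\text{ for all }i\geq1\},\\
\cO'&=\{|x|\leq v^{1/i}\text{ for all }i\geq1\},& \m'&=\{|x|\leq v^{-1/i}\text{ for some }i\geq1\}.
\end{align*}
Both rings contain $\Qb$. We put $E=\cO/\m$ and $\kappa=\cO'/\m'$, and a bar denotes reduction to $E$. If $F$ is an ultraproduct, then $E$ is complete for the rank one valuation with ring $\cO'/\m$, by countable saturation.

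Let $\mathcal R$ be the set of series $f\in\Q[X][[Y]]$, in finite tuples of variables, for which there is an integer $c$ such that
\[ \ell^cf(X,\ell^cY)\in\Z_{(\ell)}[\ell X][[Y]]\quad\text{for all primes }\ell. \]
Let $\Omega$ be either $F$, valued by $\cO$, or the complete field $E$. If $x$ has entries in the valuation ring and $y$ has entries in its maximal ideal, then $f(x,y)$ is defined. In $F$ it is computed $v$-adically in each factor, and in $E$ the series converges.

Parallel transport for an algebraic integrable connection between two points with the same residue is such an evaluation, by Taylor's formula. So is the abelian logarithm of a point with residue $0$. A derivation that obeys the chain rule for this evaluation commutes with the transport, or satisfies $D\log p=\omega(Dp)$, respectively.

A subfield of $\Omega$ is \emph{closed} if it is algebraically closed and stable under all these evaluations. Examples are the algebraic closure of an ultraproduct of complete subfields in $F$, and the algebraic closure of a complete subfield of $E$. The next lemma is proved in Appendix \ref{app:der}.

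\begin{lem}\label{lem:der}
Let $M\subset\Omega$ be closed. Given finitely many evaluations $f(x,y)$, let $\cD$ be the $\Omega$-vector space of derivations of $\Omega$ over $M$ that obey the chain rule for them.
\begin{enumerate}[label=(\alph*)]
\item On finitely many elements whose residues are algebraically independent over the residue field of $M$, the values of $D\in\cD$ can be prescribed freely.
\item If all the $x$ are defined over $M$ but some $y$ is not, then some $D\in\cD$ does not kill all the $y$.
\item The smallest closed field that contains $M$ and finitely many further elements has a residue field of finite transcendence degree over that of $M$.
\end{enumerate}
\end{lem}

\section{Reduction to a minimal counterexample}\label{sec:red}
For $p\in\A_s$, let $B_p$ be the identity component of the smallest algebraic subgroup containing $p$. Let $g(\V)$ be the dimension of the smallest algebraic subgroup containing a component of $\V_\xi$. We call $p\in\V$ \emph{exceptional} if $\A_{\pi(p)}$ is isogenous to $A_0$ and
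\begin{equation}\label{eq:exc}
\dim B_p<g(\V)-\dim\V_\xi.
\end{equation}

\begin{thm}\label{thm:exc}
If $\var(\A)=\dim S$ and $\V$ is irreducible and dominates $S$, then the exceptional points are not Zariski dense in $\V$.
\end{thm}

The statement is unaffected by generically finite base changes and by isogenies. Suppose that it fails. Choose a counterexample with $\dim S$ minimal, and then with $g(\V)$ minimal. By Theorem \ref{thm:OAI}, we have $\dim S>0$. (One may also work only with those $\V$ that generate a group with trivial trace. All our constructions preserve this class, and in it $\dim S=0$ forces $g(\V)=0$, so that there is no exceptional point.) Choose exceptional points $p_n$ that leave every proper subvariety of $\V$, and put $s_n=\pi(p_n)$.

\begin{prop}\label{prop:shape}
We may assume that $\A$ is principally polarized with level $3$ structure, that its moduli map is finite and unramified, and that the following hold.
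\begin{enumerate}[label=(S\arabic*)]
\item We have $S=S_1\times\dots\times S_r$, where $S_i$ is a smooth arithmetic quotient attached to a $\Q$-simple factor $G_i$ of the adjoint generic Mumford--Tate group. The algebraic monodromy group of $\HH$ is connected. Its Lie algebra is the horizontal subbundle $\g=\bigoplus\g_i$ of $\End\HH$, where $\g_i$ corresponds to $G_i$.
\item For $I\subset\{1,\dots,r\}$, let $\A^I$ be the largest abelian subscheme whose homology is killed by all $\g_i$ with $i\notin I$. It is the pull-back of an abelian scheme over $S_I=\prod_{i\in I}S_i$, also written $\A^I$, whose Kodaira--Spencer map is injective.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{thm:RY}, the closure of the image of $S$ in the Siegel modular variety is weakly special. Let $G$ be its generic Mumford--Tate group. The closure is the image of $\{x_0\}\times X_1\times\dots\times X_r$ for a decomposition $G^{\mathrm{ad}}=G_0\times\dots\times G_r$. Small congruence subgroups of the factors give a finite cover that satisfies (S1).

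Let $\rho_i:S\to S$ keep the $i$-th coordinate and replace the others by those of the first point $s_1$ of our sequence. We claim that, after passing to a subsequence and renumbering, every $\A_{\rho_i(s_n)}$ is isogenous to $A_0$. The argument follows \cite[Section 2]{RY24}.

Lift $s_n$ to a Hodge structure $x_n$, and let $M\subset G$ be the Mumford--Tate group of $x_1$. The isogenies give $\Q$-homomorphisms $M\to G$ that take $x_1$ to $x_n$ and are conjugate in the general linear group. They form finitely many $G(\Qb)$-conjugacy classes by Richardson's theorem \cite{Rich}. So we may assume that they are given by conjugation with elements $g_n\in G(\Qb)$.

Choose $g'\in G(\Qb)$ with the same component as $g_n$ in $G_i$ and with trivial components in the other factors. Conjugation with $g'$ gives a homomorphism $M\to G$. Its composite with the isogeny $G\to G^{\mathrm{ad}}\times G^{\mathrm{ab}}$ is defined over $\Q$. As $M$ is connected, it is itself defined over $\Q$, and it takes $x_1$ to a lift of $\rho_i(s_n)$. The two resulting representations of $M$ are isomorphic over $\Qb$, hence over $\Q$. This proves the claim.

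Now replace $\A$ by $\A\times_S\prod_i\rho_i^*\A$, $\V$ by $\V\times0$, and $A_0$ by $A_0^{r+1}$. Then (S2) holds.
\end{proof}

Properties (S1) and (S2) are inherited by $\A^I\to S_I$. We write $\g_I=\bigoplus_{i\in I}\g_i$, and $s_I$ for the projection of $s$ to $S_I$. Let $\chi_I:\A\to\A^I$ be a multiple of the projector along the unique complement, and put $\iota_I=\chi_I\circ\iota$. A point $s\in S(\Omega)$ is \emph{generic} if it lies in no proper subvariety over $\Qb$. In that case, every abelian subvariety of $\A_s$ comes from an abelian subscheme $\cH$ of $\A$. For each $\cH$ we fix $\psi_\cH\in\End(\A)$ whose kernel has identity component $\cH$. Dimensions of subgroup schemes are relative dimensions.

Let $K$ be a sufficiently large number field over which all the data are defined, including the endomorphisms and the $3$-torsion of $A_0$. By \cite{MW93}, there are isogenies
\begin{equation}\label{eq:MW}
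\phi_n:\A_{s_n}\to A_0,\qquad\deg\phi_n\leq c[K(s_n):K]^c.
\end{equation}
They are defined over $K(s_n)$. Put $H_0=H_1^{\mathrm{dR}}(A_0/K)$. Each conjugate $s$ of $s_n$ over $K$ carries the isomorphism $\iota:H_0\otimes\Qb\to\HH_s$ induced by the inverse of the conjugate isogeny. The kernel of $\iota_I$ comes from an abelian subvariety of $A_0$, which is the same for all conjugates. We use $\iota_I$ in frames for $\A^I$, with the corresponding quotient in place of $A_0$.

Fix finitely many horizontal tensors of $\HH$ over $\Qb$ whose common stabilizer has Lie algebra $\g$. We call their coordinates with respect to $\iota$ the \emph{invariants} of $\iota$.

\begin{lem}\label{lem:frames}
If $K$ is large enough, the invariants of all these $\iota$ lie in $K$. Over any field, if $D$ kills the invariants of $\iota$, then $\mu(D)\in\g$, and $D$ kills $(s_I,\iota_I)$ if and only if $\mu(D)\in\g_{I^c}$.
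\end{lem}

\begin{proof}
Each tensor is a fixed complex combination of rational Betti tensors, and an isogeny maps these to rational Betti tensors on $A_0$. So the invariants lie in a fixed finite-dimensional $\Q$-subspace of $\mathbb C$. Being algebraic, they lie in a fixed number field.

If $D$ kills the invariants, then $\mu(D)$ annihilates the tensors. The last assertion follows from (S2), since $\g_I$ acts faithfully on the homology of $\A^I$.
\end{proof}

\begin{defn}
Let $k\subset\Omega$ be fields containing $\Qb$, let $s\in S(k)$, and let $p\in\A_s(\Omega)$ and $z\in\Lie\A_s(\Omega)$. An abelian subscheme $\cH$ is \emph{full} for $(p,z)$ over $k$ if
\[ \td\bigl(k(p,z)/k(\psi_\cH p,\,d\psi_\cH z)\bigr)\geq\dim\cH. \]
We call $(p,z)$ \emph{rigid} over $k$ if only $\cH=0$ is full.
\end{defn}

Rigidity persists when $k$ is enlarged or an isogeny is applied. If $\cH$ is full of maximal dimension, then $(\psi_\cH p,d\psi_\cH z)$ is rigid. Indeed, the preimage of a non-zero full subscheme would be larger than $\cH$, and it would be full because transcendence degrees add.

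\begin{lem}\label{lem:rigid}
Let $p$ be an ultraproduct of conjugates of points $p_n$ with $n\to\infty$, and let $\mathfrak b\subset\Lie\A_s$ be the ultraproduct of the spaces $\Lie B_p$. If $s$ and $\mathfrak b$ are defined over $k$ and $z\in\mathfrak b+\Lie\A_s(k)$, then $(p,z)$ is rigid over $k$.
\end{lem}

\begin{proof}
Let $\cH\neq0$. Put $a=\dim\V-\dim\psi_\cH(\V)$ and $b=\dim(\mathfrak b\cap\Lie\cH)$. Since $p$ is a generic point of $\V$, the transcendence degree in the definition is at most $a+b$. If $g(\psi_\cH\V)=g(\V)$, then $a=b=0$. Otherwise, minimality shows that $\psi_\cH(p_n)$ is not exceptional in $\psi_\cH(\V)$ for large $n$. Comparison with \eqref{eq:exc} then gives
\[ a+b<g(\V)-g(\psi_\cH\V)\leq\dim\cH.\qedhere \]
\end{proof}

We call a prime $v$, together with an embedding $\Qb\subset\Qb_v$, \emph{admissible for $n$} if $K\subset\Q_v$, the models of the fixed data are good at $v$, and $v\nmid3\deg\phi_n$. Every conjugate $s$ of $s_n$ then lies in $S(W)$. This is because the prime-to-$v$ torsion of $A_0$ is unramified and the moduli map is finite and unramified. Moreover, $\iota$ is an isomorphism over $W$ that commutes with Frobenius. For a dense affine open $S^\circ\subset S$ with a fixed model, let $\Xi(n,v,S^\circ)$ be the set of conjugates $p$ of $p_n$ with $\pi(p)\in S^\circ(W)$.

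\section{Functional transcendence}\label{sec:ft}
In this section, $\Omega$ is algebraically closed, $p\in\A(\Omega)$, and $s=\pi(p)$ is generic. Only (S1) and (S2) are used, so the results also hold for $\A^I\to S_I$.

\begin{lem}\label{lem:vert}
Let $s\in S(k)$, $z\in\Lie\A_s(\Omega)$, and $\psi\in\End(\A)$. Let $\cD$ be an $\Omega$-vector space of derivations over $k$ with $d\psi(\eta(D))=0$ for all $D\in\cD$. If $D\mapsto(Dp,Dz)$ has rank at least $\max\{1,\dim\ker\psi\}$ on $\cD$, then $(p,z)$ is not rigid over $k$.
\end{lem}

\begin{proof}
Suppose first that some $D\in\cD$ has $Dp\neq0$ and $\eta(D)=w\in\Lie\A_s(k)$. Adjoin $\tau$ with $D\tau=1$, and apply Theorem \ref{thm:Ax} to $(p,z-\tau w)$. We obtain $\cH\neq0$ such that $\psi_\cH p$ and $d\psi_\cH z$ are defined over $C(\tau)$, while $(p,z)$ has transcendence degree at least $\dim\cH$ over $C(\tau)$. So $\cH$ is full.

If there is no such $D$, then $\eta(D)=0$ implies $Dp=0$ and $Dz=0$. Hence $\eta(\cD)=\Lie\ker\psi\neq0$. Preimages of a $k$-rational basis of this space kill $p$, and so they also kill $d\psi(z)$. They show that the identity component of $\ker\psi$ is full.
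\end{proof}

The proof of the next result adapts the differential approach to the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag, and Nagloo \cite{BCFN}.

\begin{prop}\label{prop:hor}
Let $\partial$ be a derivation of $\Omega$ with constants $C$. Let $\e=(\iota,\varepsilon)$ be a frame at $p$ such that $\theta(\partial)$ has entries in $C$, and let $z$ be the class of $\varepsilon$. Let $I$ be the set of $i$ such that $\partial$ kills the $i$-th coordinate of $s$.

If $(p,z)$ is rigid over $C(s,\iota)$, then a positive multiple of $p$ lies in $\A^I_{s_I}(C)$. Moreover, in an extension of $\Omega$ there is a field $C'\supset C$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $s_I$, $\iota_I$, $\chi_I(p)$, and $d\chi_I(z)$ are defined over $C'$.
\item Every element of $\g_{I^c}$ is $\mu(D)$ for some derivation $D$ over $C'$. In particular, $\td_{C'}C'(s,\iota)\geq\dim\g_{I^c}$ and $\td_{C'}C'(s)\geq\dim S_{I^c}$.
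\end{enumerate}
\end{prop}

\begin{proof}
Put $w=\theta(\partial)$. Enlarge $\Omega$, without adding constants, so that it contains $\tau$ with $\partial\tau=1$ and, for each eigenvalue $\lambda$ of $w$, an element $e_\lambda\neq0$ with $\partial e_\lambda=\lambda e_\lambda$. We take $e_0=1$. Put $C'=C(\tau,(e_\lambda))$, and form the matrix $R=\exp(\tau w)$ over $C'$. Then $Y=\e R^{-1}$ satisfies $\nabla_\partial Y=0$. For a derivation $D$ over $C$, put
\[ \Theta(D)=Y^{-1}\nabla_DY,\qquad\rho(D)=\bigl(D\tau,(De_\lambda/e_\lambda)\bigr). \]
If $\rho(D)=0$, then $D$ kills $C'$ and $(\nabla_D\e)\e^{-1}=Y\Theta(D)Y^{-1}$.

\emph{Step 1: monodromy.} Let $Z$ be the smooth part of the Zariski closure of $p$ over $C$. We embed a countable field of definition into $\mathbb C$ over $\Qb$. Let $N$ be the connected algebraic monodromy group of $\MM$ on $Z$. It is normal in the generic Mumford--Tate group by Andr\'e's theorem \cite[Theorem 1]{And}. Since $s$ is generic, the reductive quotient of $N$ has Lie algebra $\g_{I^c}$, and its unipotent radical is the homology of an abelian subscheme $\cH$. By the theorem of the fixed part, a multiple of $\psi_\cH(p)$ lies in $\A^I_{s_I}(C)$.

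Up to isogeny, $\cH=\cH'\times\cH''$ with $\cH'\subset\ker\chi_I$ and $\cH''\subset\A^I$. The derived algebra $\mathfrak d$ of $\Lie N$ is an extension of $\g_{I^c}$ by the homology of $\cH'$. The point $y=\chi_I(p)$ generates $\cH''$ modulo constant points. Horizontal tensors of $\HH$ on $Z$ have coordinates in $C$ with respect to $Y$, so $\mu(D)\in\g_{I^c}$ whenever $\rho(D)=0$.

\emph{Step 2: the derived algebra.} Integrability gives $\Theta([\partial,D])=\partial\Theta(D)$ and $\rho([\partial,D])=\partial\rho(D)$. So the image of $(\Theta,\rho)$ is stable under $\partial$, and hence defined over $C$. If $D$ and $D'$ have constant images, then
\[ \Theta([D,D'])=[\Theta(D),\Theta(D')],\qquad\rho([D,D'])=0. \]
Thus the image $\mathfrak n$ of $\Theta$ is a Lie algebra, and $\Theta(\ker\rho)\supset[\mathfrak n,\mathfrak n]$.

On a smooth model of $C(p,Y)$, the connection has a matrix with values in $\mathfrak n$. Hence $Y^{-1}(\Lie N)Y$ lies in the algebraic hull of $\mathfrak n$, whose derived algebra is $[\mathfrak n,\mathfrak n]$. So every element of $\mathfrak d$ equals $(\nabla_D\e)\e^{-1}$ for some $D\in\ker\rho$. This proves (ii).

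\emph{Step 3: the constant part.} Let $z'$ be the class of the splitting $\chi_IY(0,1)$ at $y$. The restriction of $\chi_IY$ to $H_0$ is constant. Therefore $Dz'-\omega(Dy)$ is a $C$-linear function of $\Theta(D)$, and the image of
\[ D\mapsto\bigl(Dz'-\omega(Dy),\rho(D)\bigr) \]
is defined over $C$. A $C$-linear form that vanishes on this image gives an identity $y^*\alpha=df+\sum a_\lambda\,d\log e_\lambda$, with $\alpha$ an invariant differential. Taking residues on a smooth projective model shows that the last sum vanishes. So the regular form $y^*\alpha$ is exact, hence zero, and $\alpha$ vanishes on $\Lie\cH''$. It follows that $D(d\chi_Iz)-\omega(Dy)$ takes every value in $\Lie\cH''$ as $D$ runs through $\ker\rho$. By Step 2, we can arrange in addition that $\mu(D)=0$, since $\mathfrak d$ acts trivially on $\MM_y$.

\emph{Step 4: conclusion.} Derivations with $\rho(D)=0$ and $\mu(D)=0$ kill $k=C'(s,\iota)$. By Steps 2 and 3, the map $\eta$ has rank at least $\dim\cH'+\dim\cH''$ on them.

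Replace $\psi_\cH$ by a multiple, so that $\psi_\cH(p)\in\A^I_{s_I}(C)$. The splitting $\psi_\cH Y(0,1)$ is killed by $\nabla_\partial$, so it differs from a constant splitting by an element of $Y(H_0\otimes C)$. Hence $\psi_\cH p$ and $d\psi_\cH z$ are defined over $k$. Thus $\cH$ is full over $k$, and rigidity gives $\cH=0$. Now $y$ and $\chi_IY$ are constant, so $\chi_I\e=\chi_IYR$ is defined over $C'$. This proves (i).
\end{proof}

\section{Ramification bounds}\label{sec:ram}
The \emph{ramification index} of a point over $\Qb_v$ is its degree over $W[1/v]$.

\begin{prop}\label{prop:ram}
For every $J\geq1$, there are an integer $e_J$ and a dense affine open $S^\circ_J\subset S$ with the following property. Let $n,v\geq e_J$, with $v$ admissible for $n$. If $p\in\Xi(n,v,S_J^\circ)$ has ramification index at most $v^J$, then its ramification index is at most $e_J$.
\end{prop}

Suppose that this fails for some $J$. We obtain a sequence of points $p$ for which $n$, $v$, and the ramification index tend to infinity. By shrinking the open set along the sequence, we ensure that the reduction of $s=\pi(p)$ to $\prod\bar{\mathbb F}_v$ is generic. The reductions of $s$ to $E$ and to $\kappa$ are then generic too.

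Let $F_0$ be the ultraproduct of the fields $W[1/v](p)$, with uniformizer $\varpi$, so that $|\varpi|^{v^J}\leq|v|$. Let $F$ be an ultraproduct of complete algebraically closed extensions, each containing a unit $t$ whose residue is transcendental over $\bar{\mathbb F}_v$. Let $L\subset F$ be the algebraic closure of $\prod W[1/v]$. Both $L\subset F$ and its residue field $\bar L\subset E$ are closed. Power series over $W$ in this section are internal.

Let $\hat A$ be the formal group of $\A_s$, with algebraic local parameters. Every $x\in\hat A(F_0)$ is $Y(\varpi)$ for a tuple $Y$ in $uW[[u]]$. For any such tuple,
\begin{equation}\label{eq:log}
\log Y(u)=\sum_{m\geq1}\lambda_mu^m\qquad\text{with $m\lambda_m$ integral}.
\end{equation}
When $|u|\leq|\varpi|$, the terms with $v^{J+1}\mid m$ contribute an element of $\m$. The other terms have coefficients in $v^{-J}W$. In particular, $\log x$ has coordinates in $\cO$.

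\begin{lem}\label{lem:ram}
Let $x\in\hat A(F_0)$ and $z=\log x$. If $(\bar x,\bar z)$ is rigid over $\bar L$, then $\bar x$ is defined over $\bar L$.
\end{lem}

\begin{proof}
If $x\equiv0$ modulo $\m'$, this follows from Lemma \ref{lem:der}(b) in $E$ and Lemma \ref{lem:vert} with $\psi=1$. We assume that $x\not\equiv0$ and show that $(\bar x,\bar z)$ is not rigid.

\emph{Step 1: a derivation of $\kappa$.} Let $a$ be maximal such that $x\equiv Y(\varpi^{v^a})$ modulo $\m'$ for some tuple $Y$ in $uW[[u]]$. We have $0\leq a<J$. Put $\varpi_0=\varpi^{v^a}$.

Consider the map $\prod W[[u]]\to\kappa$ given by $u\mapsto\varpi_0$. A series whose reduction modulo $v$ has order $m$ lies in the kernel exactly when $\varpi_0^m\in\m'$. So the kernel is stable under $u\,d/du$, and this operator induces a derivation $\partial$ on the image. The residue of $t$ is transcendental over the image, so we can extend $\partial$ to $\kappa$ with $\partial t=-1$. Its field of constants $C$ contains the residues of all series in $\varpi_0^v$.

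If $\partial$ kills the residue of $f(\varpi_0)$, then the terms of $f$ with exponent prime to $v$ contribute an element of $\m'$. Hence
\begin{equation}\label{eq:level}
f(\varpi_0)\equiv f_1(\varpi_0^v)\pmod{\m'}
\end{equation}
for some series $f_1$. By the maximality of $a$, the residue $x_\kappa$ of $x$ satisfies $\partial x_\kappa\neq0$.

\emph{Step 2: a truncated logarithm.} With the notation of \eqref{eq:log}, put
\[ \varpi_1=\varpi_0^v(1+vt),\qquad z_1=\sum_m\lambda_{vm}\varpi_1^m,\qquad w=\sum_{v\mid m}m\lambda_m\varpi_0^m. \]
Since $(1+vt)^m\equiv1+mvt$ modulo $mv^2$, we have
\[ z-z_1\equiv\sum_{v\nmid m}\lambda_m\varpi_0^m-tw\pmod{\m'}. \]
The right-hand side is integral. Its residue $z_\kappa$ satisfies
\[ \partial z_\kappa=\sum_mm\lambda_m\varpi_0^m=\omega(\partial x_\kappa). \]
Theorem \ref{thm:Ax} gives $\cH\neq0$ such that $\partial$ kills $\psi_\cH(x_\kappa)$ and
\begin{equation}\label{eq:axram}
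\td_CC(x_\kappa,z_\kappa)\geq\dim\cH+1.
\end{equation}
By \eqref{eq:level}, the point $\psi_\cH(x)$ is congruent modulo $\m'$ to $q=Y_1(\varpi_1)$ for some tuple $Y_1$ in $uW[[u]]$.

Let $M$ be the algebraic closure of the smallest complete subfield of $E$ that contains $\overline{f(\varpi_1)}$ for all $f\in\prod W[[u]]$. It is closed and contains $\bar L$. By the remarks after \eqref{eq:log}, the reductions of $q$, $\log q$, and $z_1$ are defined over $M$.

\emph{Step 3: the residue field of $M$.} We claim that this field generates an extension of $C$ of transcendence degree at most $1$.

Start with $Q=v$. Whenever $Q(\varpi_1)/\varpi_1^m$ is a $v$-adic unit with residue $b\in\bar{\mathbb F}_v$, replace $Q$ by $Q-[b]u^m$, where $[b]$ is the Teichm\"uller lift. In each factor of the ultraproduct this process stops, because $\varpi_1$ is transcendental over $W[1/v]$. At the end, either $|Q(\varpi_1)|$ is not an integral power of $|\varpi_1|$, or some $Q(\varpi_1)/\varpi_1^m$ has transcendental residue.

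Since $Q$ and $u$ generate the maximal ideal of $W[[u]]$, every series can be written as $\sum_if_iQ^i$, where the $f_i$ have Teichm\"uller coefficients. There is no cancellation among the terms $f_i(\varpi_1)Q(\varpi_1)^i$ with $i<v$. In the second case this is clear. In the first case the non-zero terms have distinct absolute values, because $|Q(\varpi_1)|\in|\varpi|^\Z$ and $|\varpi_1|=|\varpi|^{v^{a+1}}$.

As $|Q(\varpi_1)|\leq|v|$, the series converges in $E$. So the residue field of $M$ is algebraic over the field generated by the residues of those units of $\cO'$ that have the form $Q(\varpi_1)^i\varpi_1^mf(\varpi_1)$, with $i\in\Z$, $m\in\prod\Z$, and $f$ an invertible series. These units form a group, and those with $i=0$ have residues in $C$. The claim follows.

\emph{Step 4: lifting to $E$.} By \eqref{eq:axram} and Step 3, at least $\dim\cH$ coordinates of $(x,z-z_1)$ have residues that are algebraically independent over the residue field of $M$. Apply Lemma \ref{lem:der}(a) in $E$ to the evaluation $\log(\psi_\cH x-q)$. We obtain a space of derivations over $M$ with rank at least $\dim\cH$ on $(\bar x,\bar z)$. They satisfy $d\psi_\cH(\eta(D))=0$, because
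\[ d\psi_\cH(z)=\log q+\log(\psi_\cH x-q). \]
Lemma \ref{lem:vert} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ram}]
Write $p=p_0+x$ with $p_0\in\A_s(\prod W)$ and $x\in\hat A(F_0)$, and put $z=\log x$. By Lemma \ref{lem:rigid}, the pair $(x,z)$ is rigid over $L$.

Let $\cH$ be full of maximal dimension for $(\bar x,\bar z)$ over $\bar L$. By Lemma \ref{lem:ram}, the point $\psi_\cH(x)$ is congruent modulo $\m$ to some $q\in\A_s(L)$. Also $\log q$ is defined over $L$. The derivations of $F$ over $L$ that obey the chain rule for $\log(\psi_\cH x-q)$ therefore satisfy $d\psi_\cH(\eta(D))=0$.

By Lemma \ref{lem:der}(a), they have rank at least $\dim\cH$ on $(x,z)$. If $\cH=0$, their rank is still positive by Lemma \ref{lem:der}(b): the point $x$ is not defined over $L$, since its ramification index is unbounded. In both cases, Lemma \ref{lem:vert} contradicts rigidity.
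\end{proof}

\section{Counting points of bounded ramification}\label{sec:count}

\begin{prop}\label{prop:count}
For every $e\geq1$, there are $c_1$ and a dense affine open $S^\circ\subset S$ with the following property. Let $n,v\geq c_1$, with $v$ admissible for $n$. Let $\Xi$ be the set of points of $\Xi(n,v,S^\circ)$ with ramification index at most $e$. Then
\begin{enumerate}[label=(\roman*)]
\item $\pi(\Xi)$ meets at most $v^{c_1}$ residue classes, and
\item each fiber of $\pi$ contains at most $v^{c_1}$ points of $\Xi$.
\end{enumerate}
\end{prop}

\subsection{Choice of a generic conjugate}
Suppose that the proposition fails. As before, we obtain a sequence with $n,v\to\infty$ and an internal set $\Xi$ whose points lie above points of $S$ with generic reduction. If (i) fails, the \emph{size} of an internal subset of $\Xi$ is the number of residue classes met by its image in $S$. If (ii) fails, we restrict $\Xi$ to one fiber, and size means cardinality. An internal subset is \emph{wide} if its size exceeds $v^i$ for all $i$. Thus $\Xi$ is wide. An internal set is \emph{small} if it has at most $v^i$ elements for some $i$.

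Let $F=\bigcup_m\prod W_m[1/v]$. This field is algebraically closed, and $\sigma$ acts on $F$ and on $E$.

Consider the countably many maps $p\mapsto\chi(p)\bmod v^j$, where $\chi:\A\to\A^I$ is a homomorphism and $\chi(p)$ is viewed as a point of the family over $S_I$. Go through them in turn and, whenever possible, shrink $\Xi$ to a wide subset on which the map is constant. By countable saturation, the intersection of these subsets contains a wide set, which we again call $\Xi$. Each map is now either constant on $\Xi$ or non-constant on every wide subset.

Fix $p^\circ\in\Xi$ and a frame $(\iota^\circ,\varepsilon^\circ)$ at $p^\circ$, with $\varepsilon^\circ$ integral and $\varphi$-invariant. By the L\"owenheim--Skolem theorem, there is a countable elementary substructure $\cN$ of the internal universe that contains all these data. The field $L_0=F\cap\cN$ is closed and stable under $\sigma^{\pm1}$. It contains the invariants of $\iota$, which are the same for all conjugates, and the entries of the Frobenius matrix $\Phi_0$ of $A_0$. These entries are fixed by $\sigma$.

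By saturation, we can choose $p\in\Xi$ outside every subset of $\Xi$ that belongs to $\cN$ and is not wide. Let $s=\pi(p)$. Choose an integral invariant splitting $\varepsilon$ at $p$, with class $z$.

Call a point over $\prod W_m$ \emph{thin} if, for every $j$, its class modulo $v^j$ lies in a small set that belongs to $\cN$. This depends only on the reduction of the point to $E$. We have
\begin{equation}\label{eq:thin}
\chi(p)\text{ is thin}\quad\Longrightarrow\quad\chi(p)\equiv\chi(p^\circ)\pmod\m.
\end{equation}
Indeed, the preimage in $\Xi$ of each of the small sets is wide. So one of the fibers of $\chi\bmod v^j$ is wide, and this map is constant on $\Xi$.

Let $\bC$ be the set of $x\in E$ such that $\bar L_0(x,\sigma x,\sigma^2x,\dots)$ has finite transcendence degree over $\bar L_0$. It is an algebraically closed field, stable under $\sigma^{\pm1}$.

\begin{lem}\label{lem:C}
If $x\in\prod W_m$ and $\bar x\in\bC$, then $x$ is thin.
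\end{lem}

\begin{proof}
We have $P(x,\sigma x,\dots,\sigma^hx)\in\m$ for a polynomial $P$ over $L_0\cap\cO$ with $\bar P\neq0$. We may assume that $P$ has coefficients in $\prod W_m$. Suppose inductively that $x=x_0+v^{i/m}x_1$, with $x_0$ in a small set that belongs to $\cN$. Substitute this into $P$, divide by the content, and reduce. The content has bounded valuation, so the residue $b$ of $x_1$ satisfies $P_1(b,b^v,\dots,b^{v^h})=0$. Here $P_1$ is non-zero, has bounded degree, and depends only on $x_0$. Since $v$ exceeds that degree, there are at most $v^{h+1}$ possibilities for $b$.
\end{proof}

\subsection{Derivations from Frobenius}

\begin{lem}\label{lem:dich}
Let $\chi:\A\to\A^I$ be a homomorphism, and equip $y=\chi(p)$ with the frame $\e=(\iota_I,\chi\varepsilon)$. If $y$ is not thin, then there is a derivation $\partial$ of $E$ over $\bC$ such that $\partial\bar y\neq0$ and $\theta(\partial)$ has entries in $\bC$.
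\end{lem}

\begin{proof}
Lift $y$ to a chart $X$ from Lemma \ref{lem:frob} for the family $\A^I\to S_I$. For $k\in\Z$, let $y_k$ and $\e_k$ be the reductions to $E$ of $\sigma^ky$ and $\sigma^k\e$. Let $\theta_k$ be the form attached to $\e_k$, and let $\Psi_k$ be the reduction of $\Phi(\sigma^ky,\sigma^{k+1}y)$. We write $\Phi_0$ also for the Frobenius matrix on the source of $\e$, so that $\Psi_k\e_{k+1}=\e_k\Phi_0$. Since $\Phi$ is horizontal, a derivation $D$ over $\bC$ obeys the chain rule for $\Psi_k$ if and only if
\begin{equation}\label{eq:rec}
\theta_{k+1}(D)=\Phi_0^{-1}\theta_k(D)\Phi_0.
\end{equation}

Let $\cD$ be the space of $D$ that satisfy \eqref{eq:rec} for all $k$, and put $\cT_k=\theta_k(\cD)$. The map $D\mapsto\sigma D\sigma^{-1}$ preserves $\cD$, and $\theta_{k+1}(\sigma D\sigma^{-1})=\sigma\theta_k(D)$. Hence
\[ \sigma\cT_0=\cT_1=\Phi_0^{-1}\cT_0\Phi_0. \]
The field of definition of $\cT_0$ over $\bar L_0$ is therefore stable under $\sigma$. So $\cT_0$ is defined over $\bC$.

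Suppose that no $\partial$ as in the lemma exists. Then every derivation over $\bC$ with $\theta_0(D)\in\cT_0$ kills $y_0$, because it is a linear combination of derivations whose $\theta_0$ has entries in $\bC$. Applying $\sigma^k$, we see that $\theta_k(D)\in\cT_k$ implies $Dy_k=0$.

Since $\theta_0$ has finitely many entries, there is $h$ such that the conditions \eqref{eq:rec} for $-h\leq k<h$ already imply $\theta_0(D)\in\cT_0$. They then imply $\theta_k(D)\in\cT_k$, and hence $Dy_k=0$, for all $|k|\leq h$.

Consider the polynomial relations over $\bC$ among $y_{-h},\dots,y_h$ and $\Psi_{-h},\dots,\Psi_{h-1}$. Substituting the function $\Phi$ turns them into analytic equations on $X^{2h+1}$. A tangent vector at $(y_k)$ that annihilates these equations extends to a derivation of $E$ over $\bC$ which satisfies \eqref{eq:rec} in this range. So it is zero. We can therefore select a square subsystem with integral coefficients whose Jacobian determinant has finite valuation, say at most $i$.

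Let $j>2i$. Replace $\Phi$ by a polynomial approximation from Lemma \ref{lem:frob}, and the coefficients by approximations from Lemma \ref{lem:C}, so that the system and its Jacobian are unchanged modulo $v^j$. The new system has degree at most $v^c$ and belongs to a small set of systems in $\cN$. By Hensel's lemma, $(\sigma^ky)_k$ is congruent modulo $v^{j-i}$ to one of its simple zeros. By B\'ezout's theorem, the simple zeros of all these systems form a small set. Thus $y$ is thin, a contradiction.
\end{proof}

Put $k_I=\bC(\bar s_I,\bar\iota_I)$ and $k=\bC(\bar s,\bar\iota)$.

\begin{lem}\label{lem:structure}
There are $I$, an endomorphism $\psi$ of $\A$, and a homomorphism $\chi:\A\to\A^I$ such that $\psi(\bar p)=\chi(\bar p)$, the point $\chi(p)$ is thin, and
\[ \td_kk(\bar p,\bar z)\geq\dim\ker\psi,\qquad\td(k/k_I)\geq\dim\g_{I^c}. \]
\end{lem}

\begin{proof}
We prove this for the image of $p$ under any homomorphism to any family $\A^{I_0}\to S_{I_0}$, by induction on $|I_0|$. We keep the notation $\A$, $p$, $z$, $k$ for this family and point.

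Let $\cH$ be full of maximal dimension for $(\bar p,\bar z)$ over $k$. Put $(p_1,z_1)=(\psi_\cH p,d\psi_\cH z)$, so that $(\bar p_1,\bar z_1)$ is rigid over $k$. If $p_1$ is thin, take $I=I_0$ and $\psi=\chi=\psi_\cH$.

Otherwise, apply Lemma \ref{lem:dich} and then Proposition \ref{prop:hor} to $\bar p_1$. We obtain $I_1$ and $C'$ such that a multiple of $\bar p_1$ is a $\partial$-constant point of $\A^{I_1}$. Since $\partial\bar p_1\neq0$, we have $I_1\neq I_0$. Put $(p_2,z_2)=(\chi_{I_1}p_1,d\chi_{I_1}z_1)$.

The field $C'$ contains $k_{I_1}(\bar p_2,\bar z_2)$. The transcendence degree of $C'k$ over $C'$ is at least $\dim\g_{I_0\setminus I_1}$. By Lemma \ref{lem:frames}, the transcendence degree of $k$ over $k_{I_1}$ is at most this number. So both are equal to it, and $k$ is algebraically independent from $C'$ over $k_{I_1}$. Consequently,
\[ \td_kk(\bar p,\bar z)\geq\dim\cH+\td_{k_{I_1}}k_{I_1}(\bar p_2,\bar z_2). \]

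Let $I$, $\psi_2$, $\chi_2$ be given by the induction hypothesis for $p_2$. Let $\chi^\perp$ be a multiple of the projector complementary to $\chi_{I_1}$ that kills $\bar p_1$. Then
\[ \psi=(\psi_2\chi_{I_1}+\chi^\perp)\psi_\cH,\qquad\chi=\chi_2\chi_{I_1}\psi_\cH \]
have the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}
Take $I$, $\psi$, $\chi$ from Lemma \ref{lem:structure}. We now pass from $E$ back to $F$.

By \eqref{eq:thin}, we have $s_I\equiv s_I^\circ$ modulo $\m$, where $s^\circ=\pi(p^\circ)$. View $\chi(p^\circ)$ as a point $q$ in the fiber of $\A$ over $(s_I^\circ,s_{I^c})$, with the splitting $\varepsilon_q$ induced by $\chi\varepsilon^\circ$. Then $\psi(p)\equiv q$ modulo $\m$, and $\nabla_D\varepsilon_q=0$ for every $D$ over $L_0$.

Let $T$ be parallel transport in $\MM$ from $q$ to $\psi(p)$. Let $T'$ be parallel transport in the homology of $\A^I$ from $s_I^\circ$ to $s_I$. Let $\varepsilon_{\log}$ be an invariant splitting at $p$ with class $\log p$. Define vectors $h$, $h'$ and a matrix $U$ over $F$ by
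\begin{equation}\label{eq:param}
\varepsilon=\varepsilon_{\log}+\iota h,\qquad\psi\varepsilon=T\varepsilon_q+\iota h',\qquad\iota_I=T'\iota_I^\circ U.
\end{equation}
All the other objects in \eqref{eq:param} are compatible with Frobenius. So $h$, $h'$, and $U$ satisfy linear $\sigma$-difference equations over $L_0$, such as $\Phi_0\sigma(h)=h$. The smallest closed field $L$ containing $L_0(h,h',U)$ is therefore stable under $\sigma$. By Lemma \ref{lem:der}(c), we have $\bar L\subset\bC$.

The abelian subvariety $\phi_n(B_{p_n})$ of $A_0$ is defined over $K$. So the space $\mathfrak b$ of Lemma \ref{lem:rigid} is defined over $L_0(s,\iota)$. Since $\log p\in\mathfrak b$, that lemma and \eqref{eq:param} show that $(p,z)$ is rigid over $L(s,\iota)$.

Let $\cD$ be the space of derivations of $F$ over $L$ that obey the chain rule for $T$ and $T'$. For $D\in\cD$, we get from \eqref{eq:param} and Lemma \ref{lem:frames} that
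\begin{equation}\label{eq:exact}
\mu(D)\in\g_{I^c},\qquad\nabla_D(\psi\varepsilon)=\mu(D)\,\iota h'.
\end{equation}
By Lemmas \ref{lem:structure} and \ref{lem:der}(a), we can prescribe $D\in\cD$ freely on $\dim\g_{I^c}$ coordinates of $(s,\iota)$ and on $\dim\ker\psi$ further coordinates of $(p,z)$. Hence $\mu:\cD\to\g_{I^c}$ is surjective, and its kernel has rank at least $\dim\ker\psi$ on $(p,z)$. On this kernel, $d\psi\circ\eta=0$ by \eqref{eq:exact}. Rigidity and Lemma \ref{lem:vert} now show that $\psi$ is an isogeny.

Suppose that there is an index $i\notin I$. The Lie algebra $\iota^{-1}\g_i\iota$ is an ideal of the stabilizer of the invariants, so it is defined over $L$. Choose an $L$-rational element $w_0$ of it that does not preserve the filtration, and choose $\partial\in\cD$ with $\mu(\partial)=\iota w_0\iota^{-1}$. Then $\partial$ moves the $i$-th coordinate of $s$ and no other. By \eqref{eq:exact}, the matrix $\theta(\partial)$ of the frame $(\iota,\psi\varepsilon)$ has entries in $L$.

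Put $I'=\{1,\dots,r\}\setminus\{i\}$. By Proposition \ref{prop:hor}, some multiple $N\psi(p)$ is a $\partial$-constant point of $\A^{I'}$, and $s$ has transcendence degree $\dim S_i$ over the constants. Recall that $p$ is a generic point of $\V$. So $N\psi$ maps $\V$ into $\A^{I'}$, and the closure $\V'$ of its image in the family over $S_{I'}$ has dimension at most $\dim\V-\dim S_i$. Thus $g(\V')=g(\V)$, and the generic fiber of $\V'$ has dimension at most $\dim\V_\xi$.

The images of the $p_n$ are dense in $\V'$ and satisfy \eqref{eq:exc}. Their fibers are isogenous to abelian subvarieties of $A_0$, and these lie in finitely many isogeny classes. This contradicts the minimality of $\dim S$.

Hence $I=\{1,\dots,r\}$, so $s$ is thin. If (i) fails, then $p$ lies in a subset of $\Xi$ that belongs to $\cN$ and is not wide, contrary to its choice.

If (ii) fails, then $s=s^\circ$, $q$, $\log q$, and $\mathfrak b$ are defined over $L_0$, but $\psi(p)$ is not. Apply Lemma \ref{lem:der}(b) to $\log(\psi p-q)$. By Lemma \ref{lem:vert}, the pair $(p,\log p)$ is not rigid over $L_0$. This contradicts Lemma \ref{lem:rigid}.\qed

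\section{Reductions of Galois conjugates}\label{sec:gal}
Let $g=\dim A_0$, let $\prod T_\ell$ be the Tate module of $A_0$, and let $\mathcal G$ be the image of the absolute Galois group of $K$ in its automorphism group. Let $\mathbf G_\ell$ be the Zariski closure of the $\ell$-adic image $\mathcal G_\ell$, and let $\mathcal E_\ell$ be the commutant of $\End(A_0)$ in $\End(T_\ell)$. Write $\mathcal E_\ell\otimes\Qb_\ell=\prod\End(V_a)$. For a suitable large $K$, the following are known.
\begin{enumerate}[label=(G\arabic*)]
\item We have $\mathcal G=\prod\mathcal G_\ell$. Each $\mathbf G_\ell$ is connected, and the configuration of weights of a maximal torus is independent of $\ell$ \cite{Ser,Ser13}.
\item Each $\mathbf G_\ell$ is reductive, and each open subgroup of $\mathcal G_\ell$ spans $\mathcal E_\ell\otimes\Q$ \cite{Fal}. For large $\ell$, the ring $\mathcal E_\ell\otimes\bar\Z_\ell$ is a product of matrix algebras and is spanned by each subgroup of index at most $2g$ \cite{MW95}.
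\item The index of $\mathcal G_\ell$ in $\mathbf G_\ell(\Q_\ell)\cap\GL(T_\ell)$ is bounded independently of $\ell$. This is due to Serre and Wintenberger; see \cite{Win,Zyw}.
\item The $V_a$ are minuscule \cite[Corollary 5.11]{Pink98}. So the weights of $\bigoplus V_a$ are pairwise distinct.
\end{enumerate}
By (G4) and Chebotarev's theorem, there is a set $\mathcal P$ of primes $v$ of positive density, with embeddings $K\subset\Q_v$, such that the Frobenius element $f_v$ has distinct eigenvalues on $\bigoplus V_a$. This condition does not depend on $\ell\neq v$. Since $A_0[3]$ is rational, $f_v$ commutes with all geometric endomorphisms of the reduction of $A_0$.

Let $\nu_n$ be the number of prime divisors of $\deg\phi_n$. The next proof uses orbits of tori on lattices, as in the work of Edixhoven and Yafaev \cite{EY}.

\begin{prop}\label{prop:gal}
There are $\epsilon>0$ and $c_2$ with the following property. Let $v\in\mathcal P$ be admissible for $n$. If a proportion of at least $1-\epsilon$ of the conjugates of $s_n$ lie in $N$ residue classes modulo $v$, then
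\[ [K(s_n):K]\leq(2^{\nu_n}vN)^{c_2}. \]
\end{prop}

\begin{proof}
Let $\Lambda$ be the image under $\phi_n$ of the Tate module of $\A_{s_n}$. The conjugate $\gamma s_n$ corresponds to the lattice $\gamma\Lambda$ and to a rational polarization of $A_0$ that does not depend on $\gamma$. So $[K(s_n):K]\leq c|\mathcal G\Lambda|$. Only primes $\ell\mid\deg\phi_n$ matter, and we consider no others.

Let $\Delta$ be the discriminant of the minimal polynomial of $f_v$, so that $0<|\Delta|\leq v^c$. Let $\mathbf T\subset\mathbf G_\ell$ be a maximal torus containing $f_v$. Denote its weights by $\alpha_i$, and the projectors onto its weight spaces by $e_i$. We have $\mathbf T(\Q_\ell)\subset\Q_\ell[f_v]$. By (G3), the group $U_\ell=\mathbf T(\Q_\ell)\cap\mathcal G_\ell$ has index at most $c|\Delta|_\ell^{-c}$ in the maximal compact subgroup $\mathbf T^0$ of $\mathbf T(\Q_\ell)$. Put $U=\prod U_\ell\subset\mathcal G$.

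\emph{Step 1: one residue class accounts for at most $c$ lattices in an orbit $U\gamma\Lambda$.} Two such lattices differ by a prime-to-$v$ quasi-isogeny of the reduction of $A_0$ that preserves the polarization. It commutes with $f_v$. So it preserves the module generated by $\gamma\Lambda$ under the maximal orders of the algebras $\Q_\ell[f_v]$, which is the same for all lattices in the orbit. It is therefore an automorphism of one fixed polarized abelian variety of dimension $g$, and there are at most $c$ of these.

\emph{Step 2: if a lattice has a $U_\ell$-orbit of size $m$, then it is preserved by all $\ell^ke_i$, for some $\ell^k\leq(cm/|\Delta|_\ell)^c$.} Here scalars are extended to $\bar\Z_\ell$.

Let $\alpha=\alpha_i/\alpha_j$ with $i\neq j$. By (G1), there is a cocharacter $\beta$ that pairs non-trivially with $\alpha$ and has bounded pairings with all weights. For a unit $b$ of the splitting field of $\mathbf T$, the norm of $\beta(b)$ lies in $\mathbf T^0$. The value of $\alpha$ on it is $\prod_\tau\tau(b)^{n_\tau}$, where $\tau$ runs through the Galois group and the integers $n_\tau$ are bounded and not all zero.

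Take $b=\exp(\ell^2x)$. The discriminant of the splitting field has bounded valuation, so $\sum n_\tau\tau(x)$ has bounded valuation for some integral $x$. Hence the subgroup $\{|\alpha-1|_\ell<\ell^{-h}\}$ has index at least $\ell^{h-c}$ in $\mathbf T^0$. If $\ell\nmid\Delta$, the splitting field is unramified, of degree $d$ say. For large $\ell$, our map on its residue field is a power map whose exponent is non-zero and at most $c\ell^{d-1}$ in absolute value. So in this case the index for $h=0$ is at least $\ell/c$.

The stabilizer of the lattice has index $m'\leq cm|\Delta|_\ell^{-c}$ in $\mathbf T^0$. It cannot be covered by $4g^2$ subgroups of index greater than $4g^2m'$. So it contains an element $x$ with $|\alpha_i(x)-\alpha_j(x)|_\ell\geq\ell^{-h}$ for all $i\neq j$. We can take $h=0$ if $\ell\nmid\Delta$ and $\ell>cm'$, and $\ell^h\leq cm'\ell^c$ otherwise. In both cases $\ell^h\leq(cm/|\Delta|_\ell)^c$. Lagrange interpolation expresses $\ell^{2gh}e_i$ as an integral polynomial in $x$.

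\emph{Step 3: there are $\gamma_1,\dots,\gamma_t\in\mathcal G$ such that the products of at most $4g^2$ elements $\gamma_j^{-1}e_i\gamma_j$ span a $\bar\Z_\ell$-module containing $c_0\mathcal E_\ell$.} Here $t$ and $c_0$ are positive integers that depend only on $A_0/K$.

By (G1), we can treat each $\ell$ separately. Each $e_i$ has rank one on some $V_a$. Multiply it by an integral scalar so that it becomes primitive in $\mathcal E_\ell\otimes\bar\Z_\ell$.

Let $\ell$ be large, and reduce modulo the maximal ideal. The algebra generated by the conjugates of this element is normalized by $\mathcal G_\ell$, so it acts semisimply on the reduction of $V_a$. The isotypic components are permuted by $\mathcal G_\ell$, so there is only one of them, by (G2). Since the algebra contains an element of rank one, it acts irreducibly. Burnside's theorem and Nakayama's lemma now give the claim with $c_0=1$.

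For each of the finitely many other $\ell$, the same argument in characteristic $0$ gives a submodule of finite index. The index is bounded, because our primitive elements of rank one range over a compact set, defined over a fixed finite extension of $\Q_\ell$.

\emph{Step 4: conclusion.} Take $\epsilon=1/(4t)$. Call a conjugate good if it lies in one of the $N$ residue classes. For $\gamma$ outside a set of measure at most $2\epsilon$, at least half of the lattices in $U\gamma\Lambda$ come from good conjugates. Then $|U\gamma\Lambda|\leq cN$ by Step 1. So we can choose $\gamma$ with $|U\gamma_j\gamma\Lambda|\leq cN$ for all $j$.

The size of a $U$-orbit is the product of the sizes of the $U_\ell$-orbits. Steps 2 and 3 therefore give an integer $m\leq(2^{\nu_n}vN)^c$ such that every $m\mathcal E_\ell$ preserves $\gamma\Lambda$. Thus all conjugates of $\Lambda$ lie between a $\mathcal G$-stable lattice and its multiple by $m$. There are at most $m^{4g^2}$ such lattices.
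\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:ML}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:exc}]
Consider the minimal counterexample of Section \ref{sec:red}, and put $d=[K(p_n):K]$. By \eqref{eq:MW}, Faltings' isogeny lemma, and the comparison of the Faltings height with a Weil height \cite{Fal}, we have $h(s_n)\leq c\log2d$. Since $\dim S>0$, Northcott's theorem shows that $d\to\infty$ with $n$.

Take $e_1$ from Proposition \ref{prop:ram} with $J=1$, and $c_1$ from Proposition \ref{prop:count} with $e=e_1$. Fix an integer $J>c_1+c_2(c_1+1)$. Let $S^\circ$ be the intersection of $S_1^\circ$, $S_J^\circ$, and the open set of Proposition \ref{prop:count}.

There are $O(\log d)$ primes dividing $\deg\phi_n$. At an admissible prime $v$, a conjugate of $s_n$ outside $S^\circ(W)$ has an affine coordinate of absolute value at least $v$. By the height bound, the proportion of such conjugates exceeds $\epsilon$ for only $O(\log d)$ admissible primes. For large $n$, we can therefore choose $v\in\mathcal P$ that avoids both exceptional sets and satisfies
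\[ d^{1/J}\leq v\leq2d^{1/J}. \]

Every point of $\Xi(n,v,S^\circ)$ has ramification index at most $d\leq v^J$. By Proposition \ref{prop:ram}, the index is at most $e_J\leq v$. Applying that proposition again, now with $J=1$, shows that it is at most $e_1$. Propositions \ref{prop:count} and \ref{prop:gal} give
\[ d=[K(p_n):K(s_n)]\,[K(s_n):K]\leq v^{c_1}\bigl(2^{\nu_n}v^{c_1+1}\bigr)^{c_2}. \]
By \eqref{eq:MW} and the divisor bound, $2^{\nu_n}=d^{o(1)}$. For large $n$, this contradicts the choice of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a generically finite base change and an isogeny, $\A$ is the pull-back of an abelian scheme $\A'\to S'$ under a dominant map, with $\dim S'=\var(\A')=\var(\A)$. Let $\V'$ be the closure of the image of $\V$. Then $g(\V')$ is the relative dimension of $\A$, and the generic fiber of $\V'$ has dimension at most $\dim\V-\var(\A)$. So the points in Theorem \ref{thm:main} map to exceptional points of $\V'$, and Theorem \ref{thm:exc} applies.
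\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ML}]
We use Pink's device \cite{Pink05} of adding the generators as coordinates. Let $Y$ be a component of $\V_\xi$. Let $G$ be the smallest algebraic subgroup of $\A_\xi\times\mathcal B_\xi$ that contains $Y\times\{P\}$, and let $G'$ be its image in $\mathcal B_\xi$. For $p\in\Gamma_s$, we have
\[ \dim B_{(p,P(s))}=\dim B_{P(s)}\leq\dim G'. \]
Theorem \ref{thm:exc}, applied to $\V\times_SP$, gives $\dim G-\dim Y\leq\dim G'$. So $Y\times\{P\}$ is a component of the fiber of $G\to G'$ over $P$. By Poincar\'e's reducibility theorem, $Y$ is then a translate of an abelian subvariety by a point of $\Gamma_\xi$.
\end{proof}

\appendix
\section{Derivations that obey the chain rule}\label{app:der}
We prove Lemma \ref{lem:der}. The normalization in Step 2 is an idea of Denef and van den Dries \cite{DvdD}. In this appendix, $\m$ denotes the maximal ideal of the valuation ring of $\Omega$.

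\emph{Step 1: Weierstrass division.} For a subfield $k$ of the valuation ring, let $k\{Y\}$ be the ring of series $f(x,Y)$, with $f\in\mathcal R$ and $x$ a tuple in $k$. Such a series can be evaluated on tuples in $\m$. The value does not depend on the presentation, because the ideal of relations of $x$ is finitely generated.

Weierstrass division holds in $k\{Y\}$. Indeed, let $f$ be regular of order $d$ in the last variable $Y_r$. After rescaling and changing the presentation, we may assume that $f(X,0,Y_r)=Y_r^d+\cdots$. Put $a=c(d+2)$ and $b=2c+ad$, with $c$ as in the definition of $\mathcal R$. Multiply $Y_r$ by $\ell^a$ and the other variables $Y_i$ by $\ell^b$, and divide by $\ell^{ad}$. For every $\ell$, the result is a regular series over $\Z_{(\ell)}[\ell X]$. So formal division by $f$ preserves $\mathcal R$. As usual, it follows that $k\{Y\}$ is a Noetherian local ring.

Choose a coefficient field $k_M$ of $M$. For (a), extend it to a coefficient field $k$ of $\Omega$ that contains the given elements. For (b), take $k=k_M$. Let $\cT_r$ be the ring of functions on $\m^r$ of the form $b\,f(\lambda,Y)$, with $b\in M$, $\lambda$ a tuple in $\m\cap M$, and $f\in k\{\Lambda,Y\}$. Writing each $x$ as an element of $k$ plus an element of $\m$, we can express all the given evaluations as values of functions in $\cT_r$ at one point $y$. In (b), this point is the tuple of the given $y$.

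\emph{Step 2: normalization.} For $f\in k\{\Lambda,Y\}$, there is a smallest ideal $\mathfrak a\subset k_M\{\Lambda\}$ with $f\in\mathfrak a\,k\{\Lambda,Y\}$. To construct it, present $f$ by a tuple $x$ and specialize $x$ by all $k_M$-homomorphisms $k_M[x]\to k_M$. Let $\mathfrak a$ be generated by the $Y$-coefficients of all these specializations. Both required properties can be checked modulo powers of the maximal ideal, by Krull's intersection theorem. There they follow from the Nullstellensatz.

Write $f=\sum g_ih_i$, with $g_i$ a minimal system of generators of $\mathfrak a$. The series $h_i(0,Y)$ are linearly independent over $k_M$. Otherwise, after a linear change of generators, we would have $h_1(0,Y)=0$. Then $\mathfrak a=(\Lambda g_1,g_2,\dots)$, contrary to Nakayama's lemma.

If all $g_i(\lambda)$ vanish, then $f(\lambda,Y)$ is the zero function. Otherwise, let $b$ be one of the $g_i(\lambda)$ with least valuation, and write $g_i(\lambda)/b=a_i+\lambda_i'$ with $a_i\in k_M$ and $\lambda_i'\in\m\cap M$. Then
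\[ f(\lambda,Y)=b\,f'(\lambda,\lambda',Y),\qquad f'=\sum(a_i+\Lambda_i')h_i,\qquad f'(0,0,Y)\neq0. \]
After a linear change of $Y$, Weierstrass preparation writes this function as a unit times a monic polynomial in $\cT_{r-1}[Y_r]$. In particular, it is not zero. So a presentation gives the zero function only if all $g_i(\lambda)$ vanish. It follows that the operators $\partial/\partial Y_i$, and every derivation $\delta$ of $k$ over $k_M$, act in a well-defined way on $\cT_r$.

\emph{Step 3: extension.} We claim that for each $\delta$ there is a derivation $D$ of $\Omega$ such that
\begin{equation}\label{eq:chain}
D(f(y))=(\delta f)(y)+\sum_i\frac{\partial f}{\partial Y_i}(y)\,Dy_i\qquad(f\in\cT_r).
\end{equation}
If no non-zero $f$ vanishes at $y$, then \eqref{eq:chain} defines $D$ on the values of $\cT_r$, for any choice of the $Dy_i$, and we extend it to $\Omega$. Otherwise, after a linear change, a Weierstrass polynomial $P\in\cT_{r-1}[Y_r]$ vanishes at $y$. By induction, take $D$ for $(y_1,\dots,y_{r-1})$. Every $f$ is the sum of a multiple of $P^2$ and an element of $\cT_{r-1}[Y_r]$, and \eqref{eq:chain} holds for both summands.

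The derivation $D$ kills $M$ and extends $\delta$. This proves (a). In (b) we have $\cT_0=M$. As $y$ is not algebraic over $M$, the induction ends in the first case with $r>0$, and we can choose $Dy\neq0$.

For (c), any finitely many elements of the closure arise from the given elements by algebraic operations and finitely many evaluations. A derivation over $M$ that obeys the chain rule for these evaluations is determined on them by its values on the given elements. So (a) bounds the transcendence degree of the residue field by the number of given elements.\qed

\section{The degree of the Frobenius matrix}\label{app:frob}
We prove Lemma \ref{lem:frob} by the reduction procedure of Kedlaya \cite{Ked}.

Over an \'etale neighborhood of the generic point of $S$, choose a smooth projective relative curve $\mathcal C$ and a homomorphism $\A\to\operatorname{Pic}^0(\mathcal C)$ with finite kernel. By Bertini's theorem, the tautological class is represented by a divisor supported on disjoint sections, over an \'etale neighborhood $X=\operatorname{Spec}R$ of the given point. We can take these sections inside an affine open subset of $\mathcal C$ that is standard \'etale over the affine line and whose complement is a disjoint union of sections.

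Remove from this open subset the zeros of a general function of high degree that vanishes on the support of the divisor. After refining $X$, we obtain $\mathcal C^\circ=\operatorname{Spec}R'$, whose complement in $\mathcal C_X$ is again a disjoint union of sections. Then $\MM$ is a subbundle of $H^1_{\mathrm{dR}}(\mathcal C^\circ/X)$. The inclusion respects the connections, and it respects Frobenius once the Frobenius on $H^1$ is divided by $v$ \cite{ABV,AB}. We may assume that all bundles are free. We may also assume that $R$ and $R'$ are given by square systems with invertible Jacobians over \'etale coordinates $t$ and $(t,y)$, respectively.

Lift Frobenius by $t\mapsto t^v$ and $y\mapsto y^v$. The other generators $Z$ map to $Z^v+vU$, where $U=a+vG(U)$. Here $G$ is a polynomial of bounded degree, and $a$ and the coefficients of $G$ have degree at most $cv$ in the generators. By iteration, the pull-back of a basis differential has the form $\sum_kv^k\beta_k$, where $\beta_k$ is integral and has degree and pole order at most $d_k=cv(k+1)$.

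Subtract an exact form $df_k$ from $\beta_k$ to lower its pole orders to a fixed bound. We do this one order at a time, using monomials in finitely many fixed functions that have a single pole and a unit leading coefficient. There are $O(d_k)$ steps, and each raises degrees by $O(d_k)$. Beyond the fixed bound, the principal parts of $f_k$ are obtained by integrating those of $\beta_k$. So the denominator of $f_k$ is a power of $v$ that is at most $d_k$.

Hence the coordinates of the class of $\beta_k$ have degree $O(d_k^2)$ and denominator at most $d_k$. For large $v$, degrees over $\Z_v$ and over $\Q_v$ agree, by generic flatness of the graded ring of $R$. Modulo $v^j$, only boundedly many $k$ contribute. So the Frobenius matrix of $H^1$, and hence that of $\MM$, has degree at most $v^c$ modulo $v^j$.

Finally, $\Phi(x,x')$ is the product of this matrix at $x$ with parallel transport from $x'$ to the image of $x$ under the Frobenius lift. The transport is a Taylor series in $t(x)^v-t(x')$, which is divisible by $v^{1/m}$. For large $v$, only $O(mj)$ of its orders contribute modulo $v^j$ to its values and first derivatives.\qed

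\end{document}
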